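\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[authoryear]{natbib}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{ass}{Assumption}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\L}{\mathbb{L}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\et}{^{\star}}
\newcommand{\nT}{n_{\mathrm{T}}}
\newcommand{\nE}{n_{\mathrm{E}}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\newcommand{\Var}{\mathop{\rm Var}\nolimits}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Tests between sets and optimal estimation]{Tests between sets and optimal estimation for the total variation and Hellinger losses}
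\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how many observations are needed to estimate a distribution with a prescribed accuracy in an arbitrary dominated model. The loss is any distance of negative type, for instance the total variation, Hellinger or $\L_2$-distance. We show that the answer is given by the hardest test between two separated subsets of the model, up to a universal constant in the accuracy and a factor of order $(\log\log N)^3$ in the sample size, where $N$ is a covering number. Le Cam's lower bound based on two priors is therefore nearly sharp in every such model, without convexity, smoothness or any bound on the likelihood ratios. For misspecified models, we obtain a necessary and nearly sufficient condition for an oracle inequality, and the approximation factor is preserved up to a universal constant. Finally, we show that the usual reduction to tests among the points of a packing does not have this property, since it may lose a power of $\log N$.
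\end{abstract}

\maketitle

\section{Introduction}

Let $X_1,\dots,X_n$ be independent with common distribution $P\et$, let $\sM$ be a model for $P\et$ and let $\ell$ be a loss function. One would like an estimator $\widehat P$ that satisfies, with high probability,
\begin{equation}\label{eq-oracle}
\ell(P\et,\widehat P)\le a\,\ell(P\et,\sM)+r,
\end{equation}
where $a$ is a constant and the remainder $r$ is as small as the model permits. The aim of this paper is to determine how small that is, for an arbitrary model.

The general methods that lead to \eqref{eq-oracle} are built on robust tests between pairs of points of $\sM$. They go back to \citet{LeCam73} and \citet{Birge83,Birge06} for the Hellinger loss, and to \citet{Yatracos85} and \citet{DL01} for the total variation loss. They were developed further by \citet{BBS17} and \citet{BB18}, and \citet{Baraud21} placed many losses in a single framework. See also \citet{CL26} for recent work. In all these results $r$ is expressed through an entropy or a VC-dimension. For instance, if $\sM$ is covered by $N$ balls of radius $\eps$, then a number of observations of order $\eps^{-2}\log N$ is enough for an accuracy of order $\eps$.

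These are upper bounds, and they need not be attained. \citet[Section~7.1]{Baraud21} gives a model in which his total variation estimator has the wrong rate. Matching lower bounds are known under conditions that relate the Kullback--Leibler divergence to the Hellinger distance, as in \citet{Birge83} and \citet{YB99}, and for convex classes of bounded densities, as in \citet{SN23}. For convex models, \citet{CFHQRX24} obtain general upper and lower bounds that differ by the logarithm of a fractional covering number. For a general class of distributions, the problem of characterizing the sample size needed in total variation was raised by \citet{Diak16} and is listed as open by \citet{AAL24}. \citet{LB24} showed that no single scale-free dimension can solve it, and \citet{BBKL23} showed that the well-specified and misspecified problems have different answers.

One lower bound is available in every model. Take two priors whose supports are at distance at least $\eps$. If the two mixture distributions of the sample are close in total variation, then no estimator has accuracy $\eps/3$. This is the convex hull method of \citet{Kraft55} and \citet{LeCam73,LeCam86}, also known as the method of two fuzzy hypotheses \citep[Section~2.7]{Tsy09}. Denote by $\nT(\eps)$ the smallest sample size at which no such pair of priors exists, and by $\nE(\eps)$ the smallest sample size at which accuracy $\eps$ can be reached. For a real-valued parameter, \citet{DoLiu91} turned such tests into an estimator by a binary search. For a whole distribution, a test yields one bit whereas the estimator has to find $\log N$ bits, so that one might expect a factor $\log N$ between the two sample sizes.

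We prove that the gap is exponentially smaller. There are numerical constants $\kappa$ and $C$ such that, in every dominated model and for every loss of negative type,
\begin{equation}\label{eq-intro}
\nT(3\kappa\eps)\le \nE(\kappa\eps)\le C\,[1\vee\log\log N(\eps)]^{3}\,\nT(\eps),
\end{equation}
where $N(\eps)$ is the covering number at scale $\eps$. The losses covered include the total variation and Hellinger distances, the $\L_j$-distances for $1\le j\le2$ and the Wasserstein distance on the line. We do not know of an earlier converse to the two-prior bound for these losses in general models.

It is essential that $\kappa$ does not depend on the model. First, this makes \eqref{eq-intro} informative at a fixed accuracy in models of arbitrarily large dimension. Second, it allows us to characterize the oracle inequalities \eqref{eq-oracle} while keeping $a$ bounded. We also show that the standard reduction to a test among separated \emph{points}, on which the usual applications of Fano's lemma rest, cannot give such a result.

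The proof combines three ideas that have precedents. The first is to follow an information-theoretic potential along the successive posterior distributions, in the spirit of \citet{YB99}. The second is to decompose a measure, at a small cost in entropy, into pieces that are concentrated, as do \citet{Austin18} and \citet{Eldan20}. The third is the soft covering lemma of \citet{Wyner75} and \citet{HV93}, in a superposition form \citep[see][]{Cuff13}. The new step is to use them at all scales of entropy at once, so that a chaining argument produces a single pair of separated sets. We prove all the versions that we need.

Our results have limitations. The quantity $\nT$ describes a testing problem and is not a combinatorial dimension. The estimator is obtained from the minimax theorem, we give no algorithm for it, and the numerical constants are large. The $\L_j$-losses with $j>2$ and the Kullback--Leibler loss are not covered. We do not know whether the factor involving $N$ can be removed from \eqref{eq-intro}.

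The framework is described in Section~\ref{sect-frame}. The main theorem and its first consequences are in Section~\ref{sect-main}, and misspecified models are treated in Section~\ref{sect-robust}. Section~\ref{sect-pack} compares tests between sets with tests among the points of a packing. The main theorem is proven in Section~\ref{sect-proof} and the remaining results in Section~\ref{sect-other}.

\section{The statistical framework and the main assumption}\label{sect-frame}

We write $\norm{P-Q}=\sup_A|P(A)-Q(A)|$ for the total variation distance, $K(P,Q)$ for the Kullback--Leibler divergence, $H$ for the Shannon entropy and $I(\cdot\,;\cdot)$ for the mutual information. Logarithms are natural unless a base is shown. The norm of a Hilbert space is denoted by $|\cdot|$. A test is a measurable function with values in $[0,1]$, and estimators may be randomized.

\subsection{Models and losses}
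A model is a family $\{P_\theta,\ \theta\in\Theta\}$ of probabilities on a measurable space, where $\Theta$ is an arbitrary set. The loss $\ell$ is a pseudo-distance on $\Theta$. For $A,B\subset\Theta$, we denote by $\ell(A,B)$ the infimum of $\ell$ over $A\times B$. Since $\ell$ may vanish on distinct points, the framework allows for nuisance parameters.

\begin{ass}\label{ass}
The model is dominated by a $\sigma$-finite measure, and $\ell$ is of negative type, which means that $(\Theta,\sqrt\ell)$ can be mapped isometrically into a Hilbert space.
\end{ass}

We use two theorems of \citet{Schoenberg38}. The $\L_j$-distance is of negative type for $1\le j\le 2$. If $\ell$ is of negative type, then the kernel $\exp(-\ell/R)$ is positive semidefinite for every $R>0$. The total variation distance is an $\L_1$-distance between densities, the Hellinger distance is an $\L_2$-distance between their square roots, and the first Wasserstein distance on $\R$ is the $\L_1$-distance between distribution functions. They are therefore of negative type, and so is the Euclidean distance between the values of any vector-valued parameter.

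Let $N(\eps)$ be the smallest number of closed $\ell$-balls of radius $\eps$, with centres in $\Theta$, that cover $\Theta$. We set
\[
L(\eps)=\max\left\{1,\lceil\log_2\log N(\eps)\rceil\right\}.
\]

\subsection{Two sample sizes}
For a finitely supported probability $\pi$ on $\Theta$, let $P_\pi^{(n)}=\sum_\theta\pi(\theta)P_\theta^{\otimes n}$. We define $\nT(\eps)$ as the smallest $n\ge1$ such that
\begin{equation}\label{def-nT}
\big\|P_{\pi_0}^{(n)}-P_{\pi_1}^{(n)}\big\|\ge\frac12
\end{equation}
for all finitely supported $\pi_0,\pi_1$ whose supports are at distance at least $\eps$. We define $\nE(\eps)$ as the smallest $n\ge1$ for which some estimator $\widehat\theta$, based on $n$ observations, satisfies $\P_\theta[\ell(\theta,\widehat\theta)\le\eps]\ge3/4$ for all $\theta\in\Theta$. Both quantities may be infinite.

\subsection{Some heuristics}
Suppose that a posterior distribution remains spread out when a new block of observations is added. We look for two separated sets that this block cannot distinguish. A first attempt is to draw a random codebook from the posterior. If the logarithm of its size exceeds the information carried by the block, then the mixture over the codebook looks like the mixture over the whole posterior. If the codebook is also small, then a typical parameter is far from it.

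The two requirements may be incompatible, because the spread of the posterior can be shared among about $\log\log N$ components whose entropies are of very different orders. A single codebook only accounts for one of them. We therefore describe the parameter by successive refinements and draw a random \emph{tree}, with one generation for each order of entropy. The refinements are chosen by minimizing a potential. This choice makes the increments along the tree sub-Gaussian, and it ensures that the potential decreases whenever the block is informative about one of the generations.

\section{Estimation from tests between sets}\label{sect-main}

\subsection{The main result}
From now on, $\kappa=10^5$.

\begin{thm}\label{thm-main}
There is a numerical constant $C$ with the following property. Let Assumption~\ref{ass} hold, let $\xi>0$, and let $\eps>0$ be such that $N(\eps)$ and $\nT(\eps)$ are finite. For every
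\[
n\ge C(1+\xi)L^3(\eps)\,\nT(\eps),
\]
there is an estimator $\widehat\theta$, based on $n$ observations and taking finitely many values, such that
\[
\sup_{\theta\in\Theta}\P_\theta\big[\ell(\theta,\widehat\theta)>\kappa\eps\big]\le e^{-\xi}.
\]
In particular, $\nE(\kappa\eps)\le3CL^3(\eps)\,\nT(\eps)$ when $C$ is chosen to be an integer. Conversely, $\nT(3\eps)\le\nE(\eps)$ for all $\eps>0$.
\end{thm}

The proof is given in Section~\ref{sect-proof}. The converse part is the classical lower bound.

Let us translate the theorem into rates. Let $\omega_n=\inf\{\eps,\ \nT(\eps)\le n\}$ be the two-prior bound and $r_n=\inf\{\eps,\ \nE(\eps)\le n\}$ the minimax rate, so that $r_n\ge\omega_n/3$. Assume that $\log N(\eps)$ is at most polynomial in $1/\eps$. Then $L(\eps)=O(\log(1/\eps))$, whatever the degree of the polynomial. If $\omega_n$ is of order $n^{-\alpha}$, we apply the theorem with $\eps$ of order $(\log^3n/n)^\alpha$ and find that
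\[
c\,n^{-\alpha}\le r_n\le c'\left(\frac{\log^3 n}{n}\right)^{\alpha}
\]
for large $n$, where $c,c'>0$ do not depend on $n$. If $\omega_n$ is of order $(\log n)^{-\alpha}$, we apply it with $\eps=2\omega_{\lfloor\sqrt n\rfloor}$ and find that $r_n$ is exactly of order $(\log n)^{-\alpha}$.

\subsection{Real-valued functionals}
An estimator of $\theta$ provides an estimator of every Lipschitz functional of $\theta$. The next result is a converse: a whole distribution is hardly more difficult to estimate than the worst single real number attached to it.

\begin{cor}\label{cor-lip}
Let Assumption~\ref{ass} hold. Suppose that for each function $g:\Theta\to\R$ which is $1$-Lipschitz for $\ell$, there is an estimator $\widehat g$ based on $n$ observations such that $\P_\theta[|\widehat g-g(\theta)|\le\eps/3]\ge3/4$ for all $\theta$. Then $\nE(\kappa\eps)\le3CL^3(\eps)\,n$.
\end{cor}

\subsection{Comparison of experiments}
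Theorem~\ref{thm-main} carries over to estimation any comparison between two models that is valid for tests. Here is an example. Let $\{P_\theta\}$ and $\{P'_\theta\}$ be two models with the same parameter set. Following \citet{KM77}, we say that the second is \emph{less noisy} than the first if $I(U;X')\ge I(U;X)$ whenever the pair $(U,\theta)$ takes finitely many values and, given this pair, $X\sim P_\theta$ and $X'\sim P'_\theta$. This condition involves a single observation, and it does not require that $X$ can be simulated from $X'$.

\begin{cor}\label{cor-noisy}
Let both models satisfy Assumption~\ref{ass} with the same loss, and let the second be less noisy than the first. Their sample sizes $\nE$ and $\nE'$ satisfy $\nE'(3\kappa\eps)\le300\,CL^3(3\eps)\,\nE(\eps)$.
\end{cor}

Both corollaries are proven in Section~\ref{sect-pfcor}.

\section{The case of a misspecified model}\label{sect-robust}

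We now return to \eqref{eq-oracle}. Let $\sP$ be a dominated set of probabilities which contains $P\et$, and let $\ell\le1$ be a distance of negative type on $\sP$. Typically, $\sP$ is the set of all probabilities having a density with respect to a given measure, and $\ell$ is the total variation or the Hellinger distance. The model $\sM$ is any nonempty subset of $\sP$, and $L(\cdot)$ is computed from the covering numbers of $\sM$. No entropy condition is put on $\sP$.

For $A\subset\sM$ and $\eta\ge0$, let $A^\eta$ be the set of those $P\in\sP$ that satisfy $\ell(P,Q)\le\eta$ for some $Q\in A$. We say that $\sM$ is \emph{$(n,a,r)$-testable} if \eqref{def-nT} holds for all $\eta\ge0$, all $A,B\subset\sM$ with $\ell(A,B)\ge a\eta+r$, and all finitely supported priors $\pi_0$ on $A^\eta$ and $\pi_1$ on $B^\eta$. When $A$ and $B$ are single points, this asks for a robust test between two balls, as in the constructions of Le Cam, Birg\'e and Baraud. Here they are arbitrary sets.

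\begin{thm}\label{thm-robust}
Let $a\ge1$ and $r>0$.
\begin{enumerate}
\item[(i)] If an estimator based on $n$ observations satisfies \eqref{eq-oracle} with probability at least $3/4$ for every $P\et\in\sP$, then $\sM$ is $(n,3(a+1),3r)$-testable.
\item[(ii)] Suppose that $\sM$ is $(n,a,r)$-testable, that $r\le1$ and that $L(r)<\infty$. Let $\xi>0$ and
\[
m\ge C\big[1+\xi+\log\big(2+\log_2(1/r)\big)\big]L^3(r)\,n,
\]
where $C$ is the constant of Theorem~\ref{thm-main}. There is an estimator $\widehat P\in\sM$, based on $m$ observations, such that for every $P\et\in\sP$, with probability at least $1-e^{-\xi}$,
\[
\ell(P\et,\widehat P)\le16\kappa\big[a\,\ell(P\et,\sM)+r\big].
\]
\end{enumerate}
\end{thm}

The proof is in Section~\ref{sect-pfrobust}. The two parts show that an estimator derived from tests between sets reproduces, up to a universal constant, every oracle inequality that any estimator whatsoever can satisfy on $\sM$. When the entropy of $\sM$ is polynomial, the cost in sample size is a power of $\log(1/r)$. The estimator does not use the value of $\ell(P\et,\sM)$. Unlike \citet{Baraud21}, we require the data to be identically distributed and $P\et$ to belong to a dominated set.

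\section{Pairs of sets versus packings}\label{sect-pack}

Most minimax lower bounds for these losses start from a packing, that is, a family of pairwise separated points, and show that the true point cannot be identified. One may ask whether Theorem~\ref{thm-main} remains true when $\nT(\eps)$ is replaced by the sample size needed for the hardest $\eps$-packing. It does not, even if this sample size is computed exactly rather than bounded by Fano's lemma.

\begin{prop}\label{prop-pack}
For all integers $k,d\ge2$ there is a model $\sM$ on a finite set, with $\log|\sM|\le(d+1)^k\log(16kd)$, that has the following properties.
\begin{enumerate}
\item[(i)] In every subset of $\sM$ whose points are at mutual total variation distances larger than $1/k$, the true point can be identified with probability at least $3/4$ from $\lceil k\log(8k)\rceil$ observations.
\item[(ii)] If $n\le kd/4$, every estimator satisfies $\max_{P\in\sM}\E_P\|P-\widehat P\|\ge1/2$. In particular, $\nE(1/4)>kd/4$ for the total variation loss.
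\end{enumerate}
\end{prop}

The proof is in Section~\ref{sect-pfpack}. Fix $k$ as large as desired and let $d$ tend to infinity. All packings at scale $1/k$ are then identified from a bounded number of observations, while estimation with accuracy $1/4$ requires at least a constant multiple of $(\log|\sM|)^{1/(k+1)}$ observations. Packings thus lose a power of the entropy, whatever constant factor is allowed in the accuracy. In the same model, Theorem~\ref{thm-main} guarantees that two priors give a lower bound of order at least $d/\log^3d$.

\section{Proof of Theorem~\ref{thm-main}}\label{sect-proof}

We shall use the following form of the minimax theorem. In a dominated model with finitely many actions and a bounded loss, the minimax risk over randomized rules is attained, and it equals the supremum of the Bayes risks over the finitely supported priors. This follows from \citet{Fan53}, because the rules form a convex weak-$*$ compact set on which each risk is affine and continuous.

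For the converse part, let $\ell(A,B)\ge3\eps$ and let $\widehat\theta$ have accuracy $\eps$ with probability at least $3/4$. The event $\{\ell(\widehat\theta,A)\le\eps\}$ has probability at least $3/4$ on $A$ and at most $1/4$ on $B$. This gives \eqref{def-nT}, so that $\nT(3\eps)\le\nE(\eps)$.

We turn to the direct part. We write $N=N(\eps)$ and $L=L(\eps)$, and we set
\begin{equation}\label{def-const}
\tau=\frac1{132},\qquad\beta=\frac{\tau^4}{36L^2},\qquad\eta=\frac{\beta\tau^3}{4},\qquad s_j=\frac{2^j}{\tau\beta}\quad(1\le j\le L).
\end{equation}

\subsection*{Reduction to the unit sphere}
Let $R=2\eps/\tau^2$. By Schoenberg's theorem there is a map $\varphi$ from $\Theta$ to the unit sphere of a Hilbert space such that
\[
|\varphi(\theta)-\varphi(\theta')|^2=2\big(1-e^{-\ell(\theta,\theta')/R}\big)\le\tau^2\,\ell(\theta,\theta')/\eps .
\]
Let $\cN\subset\Theta$ be an $\eps$-net of cardinality $N$, and let $Z=Z(\theta)$ be the image under $\varphi$ of a point of $\cN$ closest to $\theta$. Then $Z$ takes at most $N$ values, $|Z|=1$ and $|Z-\varphi(\theta)|\le\tau$.

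Let $A,B\subset\Theta$ be finite sets such that $|Z(\theta)-Z(\theta')|\ge3\tau$ for all $(\theta,\theta')\in A\times B$. Their images under $\varphi$ are at distance at least $\tau$, hence $\ell(A,B)\ge\eps$. Apply the minimax theorem to the parameter set $A\times B$, with risk $\E_\theta\psi+\E_{\theta'}(1-\psi)$. By \eqref{def-nT}, it provides a test $\psi$ based on $\nT(\eps)$ observations such that $\E_{\theta'}\psi-\E_\theta\psi\ge1/2$ on $A\times B$. We average $\psi$ over $40$ independent samples and compare the result with the midpoint of the gap. By Hoeffding's inequality, both errors are then at most $e^{-5}\le\tau$.

We call a \emph{block} a group $Y$ of $40\,\nT(\eps)$ observations. We have shown the following property.
\begin{itemize}
\item[(T)] If $A$ and $B$ are finite and $Z(A)$, $Z(B)$ are at distance at least $3\tau$, there is a test $\psi(Y)$ with $\E_\theta\psi\le\tau$ on $A$ and $\E_\theta\psi\ge1-\tau$ on $B$.
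\end{itemize}

\subsection*{The potential}
Let $\nu$ be a finitely supported probability on $\Theta$, and let $\theta\sim\nu$. A \emph{chain} is a sequence $(U_1,\dots,U_L)$ of random variables with finitely many values, defined jointly with $\theta$, such that $U_{j-1}$ is a function of $U_j$ for $j\ge2$. We set
\begin{equation}\label{def-Psi}
\Psi(\nu)=\inf\sum_{j=1}^L\left[\E\big|Z-\E[Z|U_j]\big|^2+\frac{I(U_j;\theta)}{s_j}\right],
\end{equation}
where the infimum runs over all chains. The constant chain shows that $0\le\Psi(\nu)\le L$. Given $\theta$, let $Y$ be a block drawn from $P_\theta$ independently of the chain. Let $\nu_Y$ be the posterior distribution of $\theta$, and let
\[
\Delta(\nu)=\Psi(\nu)-\E\,\Psi(\nu_Y).
\]
The two lemmas below are proven in Sections~\ref{sect-pfl1} and~\ref{sect-pfl2}.

\begin{lem}\label{lem-chain}
The function $\Psi$ is measurable on the set of probabilities carried by a given finite set, and the infimum in \eqref{def-Psi} is attained. An optimal chain has the following properties.
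\begin{enumerate}
\item[(i)] For every $j$ and every vector $v$, almost surely,
\[
\E\left[\exp\scal{v}{Z-\E[Z|U_j]}\,\middle|\,U_j\right]\le\exp\left(\frac{|v|^2}{2s_j}\right).
\]
\item[(ii)] $\E|Z-\E[Z|U_L]|^2\le\tau^3$.
\item[(iii)] $\sum_{j=1}^LI(U_j;Y)/s_j\le\Delta(\nu)$. In particular $\Delta(\nu)\ge0$.
\end{enumerate}
\end{lem}

\begin{lem}\label{lem-key}
If $\Delta(\nu)\le\eta$, there is $c\in\cN$ such that $\int|\varphi(\theta)-\varphi(c)|\,d\nu(\theta)\le31\tau$.
\end{lem}

\subsection*{End of the proof}
Let $T=\lceil L/(\tau\eta)\rceil=\lceil144\,\tau^{-8}L^3\rceil$. Consider a finitely supported prior $\nu_0$, and let $\nu_t$ be the posterior after $t$ blocks. The sum $\sum_{t<T}\E\Delta(\nu_t)$ telescopes and is at most $L$. Hence $\E\Delta(\nu_t)\le\tau\eta$ for some $t<T$, and Markov's inequality gives $\P[\Delta(\nu_t)>\eta]\le\tau$.

The loss $|\varphi(\theta)-\varphi(c)|$ is bounded by $2$. By Lemma~\ref{lem-key}, the Bayes risk for this loss, with actions in $\cN$, is at most $31\tau+2\tau=1/4$ after $t$ blocks, and therefore also after $T$ blocks. This holds for every $\nu_0$. By the minimax theorem, there is an estimator $\widetilde\theta\in\cN$ based on $T$ blocks such that
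\[
\sup_{\theta\in\Theta}\E_\theta\big|\varphi(\theta)-\varphi(\widetilde\theta)\big|\le\frac14 .
\]
With probability at least $3/4$ we have $|\varphi(\theta)-\varphi(\widetilde\theta)|\le1$, which means that $\ell(\theta,\widetilde\theta)\le R\log2$.

Finally, compute $\lceil8\xi\rceil$ independent copies of $\widetilde\theta$. By Hoeffding's inequality, with probability at least $1-e^{-\xi}$ more than half of them lie within $R\log2$ of $\theta$. Let $\widehat\theta$ be a copy that lies within $2R\log2$ of more than half of the copies, if there is one, and any copy otherwise. On the above event such a copy exists, the two majorities intersect, and
\[
\ell(\theta,\widehat\theta)\le3R\log2=6\cdot132^2(\log2)\,\eps\le\kappa\eps .
\]
The number of observations used is $40\lceil8\xi\rceil T\,\nT(\eps)$, which is at most $C(1+\xi)L^3\nT(\eps)$ for a numerical integer $C$. The bound on $\nE(\kappa\eps)$ follows by taking $\xi=2$. \qed

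\subsection{Proof of Lemma~\ref{lem-chain}}\label{sect-pfl1}
Fix a finite set that carries $\nu$. On the simplex of the probabilities $\rho$ carried by this set, consider the continuous functions
\[
F_j(\rho)=\E_\rho|Z-\E_\rho Z|^2-H(\rho)/s_j .
\]
Let $\nu_{U_j}$ be the conditional law of $\theta$ given $U_j$. The sum in \eqref{def-Psi} is equal to $H(\nu)\sum_js_j^{-1}+\E\sum_jF_j(\nu_{U_j})$. Choosing a chain amounts to writing $\nu$ as a finite mixture, then each component as a finite mixture, and so on $L$ times.

Set $G_{L+1}=0$, and let $G_j$ be the lower convex envelope of $F_j+G_{j+1}$. By Carath\'eodory's theorem and compactness, the envelope of a bounded lower semicontinuous function on the simplex is lower semicontinuous, and it is attained at each point by a finite mixture. Backward induction on $j$ shows that $\Psi(\nu)=H(\nu)\sum_js_j^{-1}+G_1(\nu)$ and that the infimum is attained. In particular $\Psi$ is measurable. From now on the chain is optimal.

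\smallskip
\emph{Proof of (i).} Fix $j$. Let $W$ be a binary variable generated from $(\theta,U_j)$ with independent randomness, and replace $U_l$ by $(U_l,W)$ for all $l\ge j$. This gives another chain. None of the variance terms in \eqref{def-Psi} increases, and the $j$th one decreases by $\E|\E[Z|U_j,W]-\E[Z|U_j]|^2$. For $l\ge j$, the information $I(U_l;\theta)$ increases by
\[
I(W;\theta\,|\,U_l)=I(W;\theta,U_l\,|\,U_j)-I(W;U_l\,|\,U_j)\le I(W;\theta\,|\,U_j),
\]
because $W$ and $U_l$ are independent given $(\theta,U_j)$. Since $\sum_{l\ge j}s_l^{-1}\le2/s_j$, optimality implies that
\begin{equation}\label{eq-refine}
\E\big|\E[Z|U_j,W]-\E[Z|U_j]\big|^2\le\frac{2}{s_j}\,I(W;\theta\,|\,U_j).
\end{equation}

Let $u$ be a value of $U_j$ with positive probability, let $\nu_u$ be the corresponding conditional law of $\theta$, and let $\rho\ll\nu_u$ be a probability. For a small $\alpha>0$, take $W=1$ with probability $\alpha\,(d\rho/d\nu_u)(\theta)\1_{U_j=u}$. Given $U_j=u$, the event $\{W=1\}$ has probability $\alpha$, and on this event $\theta$ has law $\rho$. The left-hand side of \eqref{eq-refine} is thus at least $\P[U_j=u]\,\alpha\,|\E_\rho Z-\E_{\nu_u}Z|^2$. Moreover,
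\[
\frac{I(W;\theta\,|\,U_j)}{\P[U_j=u]}=\alpha K(\rho,\nu_u)+(1-\alpha)K\Big(\frac{\nu_u-\alpha\rho}{1-\alpha},\nu_u\Big)=\alpha K(\rho,\nu_u)+O(\alpha^2).
\]
Letting $\alpha$ tend to $0$, we obtain $|\E_\rho Z-\E_{\nu_u}Z|^2\le(2/s_j)K(\rho,\nu_u)$. The Gibbs variational formula now gives
\begin{align*}
\log\E_{\nu_u}e^{\scal{v}{Z-\E_{\nu_u}Z}}&=\sup_{\rho\ll\nu_u}\big[\scal{v}{\E_\rho Z-\E_{\nu_u}Z}-K(\rho,\nu_u)\big]\\
&\le\sup_{x\ge0}\Big[|v|x-\frac{s_jx^2}{2}\Big]=\frac{|v|^2}{2s_j}.
\end{align*}

\emph{Proof of (ii).} Replace $U_L$ by $(U_L,Z)$. The last variance term vanishes and the last information increases by $H(Z|U_L)\le\log N$. By optimality, and since $2^L\ge\log N$,
\[
\E|Z-\E[Z|U_L]|^2\le\frac{\log N}{s_L}\le\tau\beta\le\tau^3.
\]

\emph{Proof of (iii).} Conditionally on $Y$, the variables $U_1,\dots,U_L$ form a chain for $\nu_Y$. Therefore
\[
\E\Psi(\nu_Y)\le\sum_{j=1}^L\left[\E\big|Z-\E[Z|U_j,Y]\big|^2+\frac{I(U_j;\theta\,|\,Y)}{s_j}\right].
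\]
Conditioning on $Y$ does not increase the variance terms. Since $U_j$ and $Y$ are independent given $\theta$, we have $I(U_j;\theta\,|\,Y)=I(U_j;\theta)-I(U_j;Y)$. The result follows. \qed

\subsection{Proof of Lemma~\ref{lem-key}}\label{sect-pfl2}
Take an optimal chain for $\nu$. For a value $u$ of $U_j$, we write $\nu_u$ for the conditional law of $\theta$, $z(u)$ for the conditional mean of $Z$, and $Q_u$ for the conditional law of $Y$, with density $q_u$ with respect to a fixed dominating measure $\mu$. The unconditional law of $Y$ is denoted by $Q$. Set $y_j=\beta s_j=2^j/\tau$. By Lemma~\ref{lem-chain}(iii) and \eqref{def-const},
\begin{equation}\label{eq-info}
\sum_{j=1}^L\frac{I(U_j;Y)}{y_j}\le\frac\eta\beta=\frac{\tau^3}{4}.
\end{equation}

We build a random labelled tree with $L$ generations. Its root, which forms generation $1$, receives a label $u_1$ drawn from the law of $U_1$. For $2\le j\le L$, each node of generation $j-1$ has $M_j=\lceil e^{2y_j}\rceil$ children. If the node has label $u$, the labels of its children are drawn independently from the law of $U_j$ given $U_{j-1}=u$. The labels along any fixed branch are thus distributed as $(U_1,\dots,U_L)$. Let $\bar\nu$ and $\bar Q$ be the averages of $\nu_u$ and $Q_u$ over the labels $u$ of the leaves. Then $\bar Q$ is the law of a block under the prior $\bar\nu$. Note that the tree has finitely many possible labellings.

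The proof rests on two facts, established in Sections~\ref{sect-pfl3} and~\ref{sect-pfl4}. The first says that one block cannot tell the tree from the prior. The second says that the tree is thin in any given direction.

\begin{lem}\label{lem-cover}
$\E\norm{\bar Q-Q}\le\tau$.
\end{lem}

\begin{lem}\label{lem-thin}
For every vector $v$ with $|v|\le1$, almost surely,
\[
\E\Big[\max_{u}\big|\scal{v}{z(u)-z(u_1)}\big|\ \Big|\ u_1\Big]\le\tau^2,
\]
where the maximum runs over the labels of the leaves.
\end{lem}

Let $S$ be the set of the points $z(u)$, where $u$ is the label of a leaf. Consider the following subsets of the support of $\nu$:
\[
A=\{\theta,\ \mathrm{dist}(Z(\theta),S)\le\tau\},\qquad B=\{\theta,\ \mathrm{dist}(Z(\theta),S)\ge4\tau\}.
\]
For each realization of the tree, (T) provides a test $\psi$ between $A$ and $B$. It satisfies
\[
(1-\tau)\,\nu(B)\le\int\psi\,dQ\le\int\psi\,d\bar Q+\norm{\bar Q-Q}\le\tau+\bar\nu(A^c)+\norm{\bar Q-Q}.
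\]
By Lemma~\ref{lem-chain}(ii) and Markov's inequality,
\[
\E\,\bar\nu(A^c)\le\P\big[|Z-z(U_L)|>\tau\big]\le\tau .
\]
Together with Lemma~\ref{lem-cover}, this gives $\E\,\nu(B)\le3\tau/(1-\tau)\le4\tau$.

Now draw $\theta\sim\nu$ independently of the tree. On the event $\{|Z-z(u_1)|\ge5\tau\}$, let $v$ be the unit vector in the direction of $Z-z(u_1)$, and set $v=0$ otherwise. Given $(\theta,u_1)$, the vector $v$ is fixed. By Lemma~\ref{lem-thin}, outside an event of probability at most $\tau$, all leaves satisfy $|\scal{v}{z(u)-z(u_1)}|\le\tau$. If this holds and $|Z-z(u_1)|\ge5\tau$, then for every leaf
\[
|Z-z(u)|\ge\scal{v}{Z-z(u_1)}-\scal{v}{z(u)-z(u_1)}\ge4\tau,
\]
so that $\theta\in B$. We conclude that
\[
\P\big[|Z-z(u_1)|\ge5\tau\big]\le\E\,\nu(B)+\tau\le5\tau .
\]
Since $\theta$ and $u_1$ are independent, there is a point $z_0$ of the unit ball such that $\nu(|Z-z_0|\ge5\tau)\le5\tau$. It satisfies $\int|Z-z_0|\,d\nu\le5\tau+2\cdot5\tau=15\tau$.

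Let $\varphi(c)$ be a point of $\varphi(\cN)$ closest to $z_0$. As $Z\in\varphi(\cN)$, we have $|Z-\varphi(c)|\le2|Z-z_0|$. Hence $\int|\varphi(\theta)-\varphi(c)|\,d\nu\le\tau+30\tau$. \qed

\subsection{Proof of Lemma~\ref{lem-cover}}\label{sect-pfl3}
By \eqref{eq-info}, $I(U_1;Y)\le y_1\tau^3/4=\tau^2/2$. Pinsker's inequality gives
\begin{equation}\label{eq-root}
\E\norm{Q_{u_1}-Q}\le\sqrt{I(U_1;Y)/2}\le\tau/2 .
\end{equation}
If $L=1$, then $\bar Q=Q_{u_1}$ and we are done. Assume that $L\ge2$.

For $j\ge2$ and a point $y$ with $q_{U_1}(y)>0$, let $\lambda_j(y)=q_{U_j}(y)/q_{U_1}(y)$. For fixed $y$ and given $U_1$, the sequence $(\lambda_j(y))_j$ is a nonnegative martingale with mean $1$. Under the joint law of the chain and $Y$, the variable $i_j=\log\lambda_j(Y)$ satisfies
\[
\E\,i_j=I(U_j;Y\,|\,U_1)\le I(U_j;Y)\qquad\text{and}\qquad\E\,e^{-i_j}\le1 .
\]
The function $x\mapsto x-1+e^{-x}$ is nonnegative, and it is at least $x/2$ for $x\ge2$. Therefore $\P[i_j>y_j]\le2I(U_j;Y)/y_j$, and \eqref{eq-info} yields
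\begin{equation}\label{eq-bad}
p:=\P\big[i_j>y_j\text{ for some }j\ge2\big]\le\tau^3/2 .
\end{equation}

Condition on the root and fix $y$ with $q_{u_1}(y)>0$. Let $\Lambda(y)$ be the average of $\lambda_L(y)$ over the branches of the tree, so that $\Lambda=d\bar Q/dQ_{u_1}$. Let $\Lambda'(y)$ be the average over the branches of
\[
f=\lambda_L(y)\prod_{j=2}^L\1_{\lambda_j(y)\le e^{y_j}} .
\]
We bound the variance of $\Lambda'(y)$. Two branches that share only the root are independent. If their last common node is in generation $j\ge2$, they are independent given the labels up to that node. The covariance of the two values of $f$ is then at most
\[
\E\big[(\E[f\,|\,U_j])^2\,\big|\,U_1=u_1\big]\le\E\big[\lambda_j^2(y)\1_{\lambda_j(y)\le e^{y_j}}\,\big|\,U_1=u_1\big]\le e^{y_j}.
\]
The proportion of the ordered pairs of branches that share a node of generation $j$ is at most $1/M_j$. Hence
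\[
\Var\big(\Lambda'(y)\,\big|\,u_1\big)\le\sum_{j=2}^L\frac{e^{y_j}}{M_j}\le\sum_{j\ge2}e^{-2^j/\tau}\le\frac{\tau^2}{4}.
\]
Write $\lambda'(y)=\E[\Lambda'(y)|u_1]\le1$. Then
\[
|\Lambda-1|\le(\Lambda-\Lambda')+|\Lambda'-\lambda'|+(1-\lambda').
\]
We integrate with respect to $q_{u_1}\,d\mu$ and take expectations. The first and third terms each contribute $p$, and the second contributes at most $\tau/2$. Thus $\E\norm{\bar Q-Q_{u_1}}\le p+\tau/4$. With \eqref{eq-root} and \eqref{eq-bad}, this proves the lemma. \qed

\subsection{Proof of Lemma~\ref{lem-thin}}\label{sect-pfl4}
We work conditionally on the root. Consider a node of generation $j\ge2$ with label $u$, and let $u^-$ be the label of its parent. Given $u^-$, the vector $z(u)-z(u^-)$ is distributed as $\E[Z|U_j]-\E[Z|U_{j-1}]$ given $U_{j-1}=u^-$. By Jensen's inequality and Lemma~\ref{lem-chain}(i) at level $j-1$,
\[
\E\exp\big(t\scal{v}{z(u)-z(u^-)}\big)\le\exp\left(\frac{t^2}{2s_{j-1}}\right)\qquad\text{for all }t\in\R .
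\]
Generation $j$ has $K_j=M_2\cdots M_j$ nodes. Since $\log M_l\le3y_l$, we have
\[
\log(2K_j)\le\log2+6y_j\le7y_j=14\beta s_{j-1}.
\]
The maximal inequality for sub-Gaussian variables, which does not require independence, gives
\[
\E\max\big|\scal{v}{z(u)-z(u^-)}\big|\le\sqrt{\frac{2\log(2K_j)}{s_{j-1}}}\le6\sqrt\beta,
\]
where the maximum runs over generation $j$. For a leaf $u$, the vector $z(u)-z(u_1)$ is the sum of one increment from each generation. The expectation in the lemma is therefore at most $6L\sqrt\beta=\tau^2$. \qed

\section{Other proofs}\label{sect-other}

\subsection{Proofs of Corollaries~\ref{cor-lip} and~\ref{cor-noisy}}\label{sect-pfcor}
Both statements are empty when the covering number involved is infinite, so we assume that it is finite.

For Corollary~\ref{cor-lip}, let $\ell(A,B)\ge\eps$ and take $g=\ell(\cdot,A)$. The event $\{\widehat g\le\eps/2\}$ has probability at least $3/4$ on $A$ and at most $1/4$ on $B$. Hence $\nT(\eps)\le n$, and Theorem~\ref{thm-main} applies.

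For Corollary~\ref{cor-noisy}, let $n=\nT(3\eps)\le\nE(\eps)$ be computed in the first model. Let $A$ and $B$ be finite sets with $\ell(A,B)\ge3\eps$, and let $\pi_0,\pi_1$ be priors on $A$ and $B$. Draw $U$ uniformly in $\{0,1\}$ and then $\theta\sim\pi_U$. If $V$ is any collection of further observations, independent of $X$ and $X'$ given $\theta$, the definition applied conditionally on $V$ gives
\[
I(U;X,V)=I(U;V)+I(U;X|V)\le I(U;V)+I(U;X'|V)=I(U;X',V).
\]
Replacing the observations one at a time, we get
\[
I(U;X_1,\dots,X_n)\le I(U;X_1',\dots,X_n').
\]
If the two conditional laws of an observation given $U$ are at total variation distance $\delta$, its information about $U$ lies between $\delta^2/2$ and $\delta\log2$. The two mixtures in the second model are therefore at distance at least $1/(8\log2)\ge1/6$.

This holds for all $\pi_0,\pi_1$. By the minimax theorem, the second model has a test based on $n$ observations whose expectations on $A$ and on $B$ differ by at least $1/6$. Averaging it over $100$ independent samples gives errors at most $e^{-100/72}\le1/4$. Thus $\nT'(3\eps)\le100\,n$, and we conclude by Theorem~\ref{thm-main}. \qed

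\subsection{Proof of Theorem~\ref{thm-robust}}\label{sect-pfrobust}
(i) Let $\delta=(a+1)\eta+r$ and $\ell(A,B)\ge3\delta$. If $P\et\in A^\eta$, then $\ell(\widehat P,A)\le\delta$ with probability at least $3/4$. If $P\et\in B^\eta$, then $\ell(\widehat P,B)\le\delta$, and hence $\ell(\widehat P,A)\ge2\delta$, with probability at least $3/4$. This gives \eqref{def-nT}.

(ii) Let $k=\lceil\log_2(1/r)\rceil$. For $0\le i\le k$, set $\eta_i=2^ir/a$ and $\eps_i=2^{i+1}r$, so that $\eps_i\ge a\eta_i+r$. Consider the parameter set
\[
\Theta_i=\{(P,Q)\in\sP\times\sM,\ \ell(P,Q)\le\eta_i\}.
\]
Under the parameter $(P,Q)$ the observations have law $P$, and the loss between $(P,Q)$ and $(P',Q')$ is $\ell(Q,Q')$. This model satisfies Assumption~\ref{ass}. Its covering number at scale $\eps_i$ is at most that of $\sM$ at scale $r$, and testability implies that $\nT(\eps_i)\le n$.

We apply Theorem~\ref{thm-main} with $\xi+\log(k+1)$ in place of $\xi$. It provides estimators $\widehat P_0,\dots,\widehat P_k\in\sM$, all computed from the same $m$ observations, such that $\ell(Q,\widehat P_i)\le\kappa\eps_i$ with probability at least $1-e^{-\xi}/(k+1)$ whenever $(P\et,Q)\in\Theta_i$. Following the method of \citet{Lepski91}, we take $\widehat P=\widehat P_{\hat\imath}$, where $\hat\imath$ is the smallest $i$ such that $\ell(\widehat P_i,\widehat P_l)\le2\kappa\eps_l$ for all $l\ge i$.

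If $\ell(P\et,\sM)\ge\eta_k$, then $a\,\ell(P\et,\sM)\ge1$ and the bound is trivial. Otherwise, let $i$ be the smallest index with $\ell(P\et,\sM)<\eta_i$, and choose $Q\in\sM$ with $\ell(P\et,Q)\le\eta_i$. With probability at least $1-e^{-\xi}$, we have $\ell(Q,\widehat P_l)\le\kappa\eps_l$ for all $l\ge i$. On this event $\hat\imath\le i$, and
\[
\ell(P\et,\widehat P)\le\ell(P\et,Q)+\ell(Q,\widehat P_i)+\ell(\widehat P_i,\widehat P_{\hat\imath})\le\eta_i+3\kappa\eps_i\le4\kappa\eps_i .
\]
It remains to note that $\eps_0=2r$, and that $\eps_i=4a\eta_{i-1}\le4a\,\ell(P\et,\sM)$ when $i\ge1$. \qed

\subsection{Proof of Proposition~\ref{prop-pack}}\label{sect-pfpack}
Set $D_0=1$. For $j=1,\dots,k$, choose a prime $q_j\in[8kdD_{j-1},16kdD_{j-1}]$ and set $D_j=D_{j-1}q_j^d$. A parameter is a tuple $f=(f_1,\dots,f_k)$, where $f_j$ is a polynomial of degree less than $d$ over the field $\mathbb F_{q_j}$. An observation from $P_f$ is a triple $(j,x,f_j(x))$, where $j$ is uniform on $\{1,\dots,k\}$ and, given $j$, the point $x$ is uniform on $\mathbb F_{q_j}$. The model has $D_k$ elements. The bound on $\log D_k$ follows from the inequality $\log(16kdD_j)\le(d+1)\log(16kdD_{j-1})$.

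(i) Two parameters that differ in only one component are at distance at most $1/k$. In a packing as in the statement, each component of a parameter is therefore determined by the others. With probability at least $7/8$, the sample contains an observation of each type $j$. We use the first observation of each type to recover $f_k,f_{k-1},\dots,f_1$ in turn.

Once $f_{j+1},\dots,f_k$ are known, the packing leaves at most $D_{j-1}$ candidates for $f_j$, namely at most one for each value of $(f_1,\dots,f_{j-1})$. Two distinct polynomials agree on fewer than $d$ points. Hence the probability that a wrong candidate agrees with the observation of type $j$ is at most $dD_{j-1}/q_j\le1/(8k)$. The total probability of failure is at most $1/4$.

(ii) Draw $f$ uniformly, and let $n_j$ be the number of observations of type $j$. By Markov's inequality, $\P[n_j\ge d]\le1/4$. If $n_j<d$, then given the data, $f_j(x)$ is uniform on $\mathbb F_{q_j}$ at every point $x$ that has not been observed with type $j$. For any estimator $\widehat P$,
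\[
1-\|P_f-\widehat P\|=\sum_{j=1}^k\sum_{x\in\mathbb F_{q_j}}\min\Big\{\frac1{kq_j},\ \widehat P\big(j,x,f_j(x)\big)\Big\}.
\]
We bound the minimum by its first argument when $n_j\ge d$ or $x$ has been observed, and by its second argument otherwise. The expectation of the sum is then at most $1/4+d/q_1+1/q_1\le1/2$. Thus $\E\|P_f-\widehat P\|\ge1/2$. As the loss is at most $1$, it exceeds $1/4$ with probability at least $1/3$, and this proves the last assertion. \qed

\end{document}
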